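\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.44cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{S}^1}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\Homeo}{\mathsf{Homeo}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\NE}{\mathsf{NE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bO}{\overline{\Omega}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem*{claim}{Claim}
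\newtheorem{claim1}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{conv}{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Classification of locally discrete groups]{Ping-pong partitions and the classification of locally discrete groups of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $r>2$, we show that a finitely generated, locally discrete group of $C^r$ circle diffeomorphisms without finite orbits either is virtually free and has ping-pong partitions, or is $C^r$ conjugate to a cocompact lattice in a finite cover of $\PSL(2,\R)$. In class $C^\omega$ this settles the ``missing piece'' conjecture, and it follows that minimal real-analytic actions of finitely generated groups are Lebesgue ergodic. For virtually free groups we construct the partitions in class $C^2$. We also prove the conjectures of Ghys, Sullivan and Hector for $C^r$ actions, $r>2$, that are topologically free on their minimal set.

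\smallskip
{\noindent\footnotesize \textbf{MSC\textup{2020}:} Primary 37C85. Secondary 37E10, 20E08, 57R30.}
\end{abstract}

\maketitle

\section{Introduction}

This paper is about finitely generated subgroups $G$ of the group $\Diff^r_+(\T)$ of orientation-preserving $C^r$ diffeomorphisms of $\T=\R/\Z$. If $G$ has no finite orbit, it has a unique minimal invariant compact set $\Lambda$, which is the circle or a Cantor set. We call $G$ \emph{locally discrete} if no sequence in $G\setminus\{\id\}$ tends to the identity, in the $C^1$ topology, on an open interval meeting $\Lambda$.

Alonso, Alvarez, Malicet, Meni\~no Cot\'on and Triestino \cite[Theorem A]{I} proved that a locally discrete group which is \emph{real-analytic} and \emph{virtually free} has a proper ping-pong partition for each of its markings. A \emph{marking} is a proper cocompact action on a locally finite tree, without inversions, together with a connected fundamental domain. A \emph{proper ping-pong partition} \cite[Definition 6.3]{I} is a finite system of intervals that the generators move in the way they move the branches of the tree. It determines the action up to semi-conjugacy \cite[Theorem B]{I}. The case of free groups is due to Deroin, Kleptsyn and Navas \cite{DKN18}.

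Our main result removes both hypotheses. We write $\PSL^{(k)}(2,\R)$ for the $k$-fold cover of $\PSL(2,\R)$, acting on the $k$-fold cover of $\R\mathrm P^1$.

\begin{conv}
The condition $r>2$ allows every real number greater than $2$, as well as $r=\infty$ and $r=\omega$. The tree of a marking has no terminal vertex. This guarantees that every branch gives a non-empty subset of the circle, here as in the construction of \cite{I}.
\end{conv}

\begin{thmA}\label{t:A}
Let $r>2$ and let $G\subset\Diff^r_+(\T)$ be a finitely generated, locally discrete group without finite orbits. Exactly one of the following holds.
\begin{enumerate}[\rm(1)]
\item $G$ is virtually free, and has a proper ping-pong partition for every marking.
\item $G$ is $C^r$ conjugate to a cocompact lattice in $\PSL^{(k)}(2,\R)$, for some $k\ge1$.
\end{enumerate}
\end{thmA}

If the group is known to be virtually free, two derivatives are enough.

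\begin{thmA}\label{t:B}
Let $G\subset\Diff^2_+(\T)$ be a finitely generated, virtually free, locally discrete group without finite orbits. Then $G$ has a proper ping-pong partition for every marking.
\end{thmA}

For $r=\omega$, the dichotomy in Theorem \ref{t:A} is the \emph{``missing piece'' conjecture} of Alvarez \emph{et al.}\ \cite{ends}; see also \cite{I,II}. It was known for groups with an invariant Cantor set (Ghys \cite{euler}), for groups with infinitely many ends \cite{ends}, for expanding groups (Deroin \cite{Deroin}), and for one-ended, finitely presented groups of bounded torsion (Filimonov and Kleptsyn \cite{FK}, combined with \cite{ends,Deroin}). General one-ended groups were out of reach. All these results are stated in class $C^\omega$.

The classification was sought because of some old questions from foliation theory. Ghys and Sullivan conjectured that a minimal $C^2$ action of a finitely generated group is Lebesgue ergodic, and that a minimal Cantor set has measure zero. Hector conjectured that the gaps of such a Cantor set fall into finitely many orbits. The obstacle is the set of \emph{non-expandable points}
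\[
\NE=\{x\in\Lambda\mid g'(x)\le1\text{ for all }g\in G\}.
\]
Following \cite{DKN09}, we say that $G$ has \emph{property $(\star)$} if for each $x\in\NE$, and each side from which $\Lambda$ accumulates on $x$, some element fixes $x$ and no nearby point on that side. We call $G$ \emph{non-elementary} if it is finitely generated and preserves no probability measure. It is \emph{topologically free on $\Lambda$} if only the identity fixes pointwise a non-empty open subset of $\Lambda$. The next statement makes no discreteness assumption.

\begin{thmA}\label{t:C}
Let $r>2$ and let $G\subset\Diff^r_+(\T)$ be non-elementary and topologically free on $\Lambda$. If $\Lambda$ is a Cantor set or $\NE\ne\emptyset$, then $G$ is as in case {\rm(1)} of Theorem \ref{t:A}. In all cases $G$ has property $(\star)$, and:
\begin{enumerate}[\rm(1)]
\item if $\Lambda=\T$, the action is Lebesgue ergodic;
\item if $\Lambda$ is a Cantor set, it has measure zero and finitely many orbits of gaps.
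\end{enumerate}
\end{thmA}

In class $C^\omega$, item (2) is proved in \cite{DKN18}, whereas item (1) was known only for the classes of groups listed above. Real-analytic actions are always topologically free on $\Lambda$, so we obtain the following.

\begin{corA}\label{c:D}
Every non-elementary subgroup of $\Diff^\omega_+(\T)$ has property $(\star)$. Every finitely generated subgroup of $\Diff^\omega_+(\T)$ acting minimally is Lebesgue ergodic.
\end{corA}

One reason for working in class $C^\omega$ has been Hector's lemma, which says that stabilizers of points of a minimal Cantor set are cyclic. Its smooth version is a problem of Dippolito \cite{Dippolito}, known under the assumption that the germs involved are not flat (see the introduction of \cite{II}). We prove it for all group actions of class $C^r$, $r>2$.

\begin{thmA}\label{t:E}
Let $r>2$ and let $G\subset\Diff^r_+(\T)$ be finitely generated, with a minimal Cantor set $\Lambda$. If $\Lambda$ accumulates on $x$ from the right, then the right germs at $x$ of the maps $g|_\Lambda$, where $g(x)=x$, form a trivial or infinite cyclic group.
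\end{thmA}

The proofs rest on a count. In a locally discrete group, at most $C/s$ elements of controlled distortion send a given interval to one of length about $s$ (Section \ref{s:setup}). On such an image, a $C^{2+\tau}$ generator differs from a M\"obius map by $O(s^{1+\tau})$. The errors are therefore summable along any simple path in the Cayley graph, whatever its length. A variant of this count gives Theorem \ref{t:E} (Section \ref{s:mobius}). In a one-ended group we apply it to paths that stay far from the identity, and find that the linearizing coordinates at hyperbolic fixed points are projectively compatible (Section \ref{s:oneend}). The idea of deriving a projective structure from one-endedness comes from \cite{FK,ends}, where it is carried out at a non-expandable point. Working at hyperbolic points makes finite presentation unnecessary. It also avoids the convergence group theorem and the rigidity theorem of Ghys \cite{rigid}, both used in \cite{Deroin}. Section \ref{s:free} treats free groups in class $C^2$, and Section \ref{s:proofs} passes to markings and concludes.

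\begin{rem}
The conjectures of Ghys, Sullivan and Hector concern all $C^2$ actions, and we do not prove them in that generality. Section \ref{s:left} says what is left.
\end{rem}

\section{Analytic set-up: distortion and discreteness}\label{s:setup}

\subsection{Classical tools}

Let $G\subset\Diff^2_+(\T)$ be non-elementary. Intervals and maps are lifted to $\R$ when convenient. The letters $c,C$ denote positive constants that may change from line to line. We use the following facts, for which we refer to \cite{Navas}.

The set $\Lambda$ is perfect, and finitely many images of any open interval meeting $\Lambda$ cover the circle. By Sacksteder's theorem, in the form given in \cite{DKN07}, some element has a hyperbolic fixed point in $\Lambda$. Such points are then dense in $\Lambda$, and we call them \emph{hyperbolic points}. By Sternberg's theorem, a $C^r$ diffeomorphism, $r\ge2$, is $C^r$ conjugate to a linear map on the basin of an attracting hyperbolic fixed point.

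We put
\[
Ng=g''/g',\qquad \var(g;J)=\int_J|Ng|,\qquad \Delta_g(x)=|g(x)-x|.
\]
The quantity $\var$ is subadditive under composition. If $f$ has no fixed point in an interval $I$ that contains the orbit segments from $x$ to $f^k(x)$ and from $f(x)$ to $f^{k+1}(x)$, then the disjointness of fundamental domains gives
\begin{equation}\label{e:transport}
(f^k)'(x)\ge e^{-\var(f;I)}\,\Delta_f(f^k(x))/\Delta_f(x).
\end{equation}

Fix a finite symmetric generating set. A word $g=s_n\cdots s_1$ \emph{begins} with $s_1$, and its \emph{prefixes} are $g_i=s_i\cdots s_1$, with $g_0=\id$. The formula $Ng=\sum_{i<n}(Ns_{i+1}\circ g_i)\,g_i'$ gives
\begin{equation}\label{e:var}
\var(g;J)\le C\sum_{i<n}|g_i(J)|.
\end{equation}
We write $\sigma(g,x)=\sum_{i<n}g_i'(x)$.

\begin{lem}\label{l:schwartz}
For every $R$ there is $\rho>0$ such that $\sigma(g,x)\le R$ implies $e^{-1}\le g_i'(y)/g_i'(x)\le e$ for $|y-x|\le\rho$ and $i\le n$. The functions $Ng$ on $[x-\rho,x+\rho]$ have a bound and a modulus of continuity depending only on $R$.
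\end{lem}

\begin{proof}
The first assertion is the estimate of Schwartz and Sullivan; see \cite[\S2.1]{DKN18}. The second follows from the formula for $Ng$ and the uniform continuity of the functions $Ns$.
\end{proof}

\subsection{Counting elements}

A family of maps is \emph{tame} on a compact interval $J$ if the functions $Ng$ form a relatively compact subset of $L^1(J)$. By Lemma \ref{l:schwartz}, this holds for words with $\sigma(g,\cdot)$ uniformly bounded on $J$. A map $h$ is \emph{$\eps$-close} to the family if $\|Nh-Ng\|_{L^1(J)}\le\eps$ for some member $g$.

\begin{dfn}
Write $\|g\|_J=\sup_J\Delta_g+\var(g;J)$.
\begin{itemize}
\item $G$ is \emph{BV-discrete} if, for each compact interval $J$ whose interior meets $\Lambda$, the numbers $\|g\|_J$, $g\ne\id$, are bounded away from zero.
\item $G$ is \emph{discrete on $\Lambda$} if, for all compact intervals $J'\subset\operatorname{int}J$, every $g\in G$ with $\|g\|_J$ small enough fixes $\Lambda\cap J'$ pointwise.
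\end{itemize}
\end{dfn}

\begin{lem}\label{l:notions}
A non-elementary group is BV-discrete if and only if it is discrete on $\Lambda$ and topologically free on $\Lambda$. A finitely generated, locally discrete subgroup of $\Diff^2_+(\T)$ without finite orbits is non-elementary and BV-discrete, and all its rotation numbers are rational.
\end{lem}

\begin{proof}
In the first assertion, only topological freeness needs an argument. Suppose that $h$ is the identity on an open subset of $\Lambda$. This subset contains an attracting hyperbolic fixed point $z$ of some $f$, and $h'(z)=1$. In the linearizing coordinate, $f^{-m}hf^m\to\id$ in the $C^2$ topology near $z$. BV-discreteness gives $h=\id$.

If $f$ has irrational rotation number, some non-trivial powers of $f$ tend to $\id$ in the $C^1$ topology \cite{Herman,NT}. A finitely generated group with an invariant probability measure and rational rotation numbers has a finite orbit. Finally, $\|g_n\|_J\to0$ implies $C^1$ convergence to the identity on $J$. This proves the second assertion.
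\end{proof}

Note that BV-discreteness passes to non-elementary subgroups, because their minimal sets lie in $\Lambda$.

\begin{lem}\label{l:count}
Let $G$ be discrete on $\Lambda$. Fix a compact interval $J$ whose interior meets $\Lambda$, a compact interval $J'\subset\operatorname{int}J$, and a tame family on $J$. There are $\eps,C>0$ with the following property. For $s\le1$, let $P_s$ be the set of $g\in G$ that are $\eps$-close to the family and satisfy $s\le|g(J)|\le2s$. Then among any $C$ elements of $P_s$ whose images of $J$ meet a common interval of length $s$, two agree on $\Lambda\cap J'$.

If $G$ is BV-discrete, the constants can be chosen so that fewer than $C$ such elements exist, and $\#P_s\le C/s$.
\end{lem}

\begin{proof}
Suppose that the first assertion fails for $\eps=1/n$ and $C=n$, for all $n$. Let $A_n$ be the affine map sending the common interval to $[0,1]$. The restriction of $A_ng$ to $J$ is determined by $Ng$ and by the two endpoints of $A_ng(J)$. These data lie within $1/n$ of a fixed compact subset of $L^1(J)\times\R^2$. Along a subsequence we can thus choose two of the $n$ elements, $g_n$ and $h_n$, whose data have the same limit.

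Let $J''\subset\operatorname{int}J$ be a compact interval containing $J'$ in its interior. Then $k_n=g_n^{-1}h_n$ tends to $\id$ in $C^1(J'')$. Also $Nk_n=Nh_n-(Ng_n\circ k_n)k_n'$ tends to $0$ in $L^1(J'')$, as one sees by approximating $\lim Ng_n$ by continuous functions. So $k_n$ fixes $\Lambda\cap J'$ for large $n$, a contradiction.

For the last assertion, take $J'$ with interior meeting $\Lambda$, use topological freeness, and cover the circle by intervals of length $s$.
\end{proof}

\section{M\"obius approximation and stabilizers}\label{s:mobius}

In this section and the next, $G$ is non-elementary and of class $C^{2+\tau}$, with $0<\tau<1$.

\subsection{Long compositions}

M\"obius maps are taken in the coordinate of $\R$. They are increasing and have no pole on the interval under consideration.

\begin{lem}\label{l:conj}
Let $\chi$ be an increasing $C^2$ diffeomorphism of a compact interval $J$, with $\var(\chi;J)\le1$. For every M\"obius map $M$ on $J$ we have $\var(M\chi M^{-1};M(J))\le C\var(\chi;J)$, with $C$ absolute.
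\end{lem}

\begin{proof}
We may assume that $M$ has a pole $p\in\R\setminus J$. Extend $\chi$ by the identity outside $J$. Since $\chi'=1$ somewhere in $J$, the total variation of $\chi'$ on $\R$ is at most $C\var(\chi;J)$. For $x\in J$,
\[
(M\chi M^{-1})'(Mx)=\frac{\chi'(x)}{Q(x)^2},\qquad Q(x)=\frac{\chi(x)-p}{x-p}=\int_0^1\chi'\big(p+t(x-p)\big)\,dt.
\]
The function $Q$ takes values in $[e^{-1},e]$, and its variation is at most that of $\chi'$.
\end{proof}

\begin{lem}\label{l:mobius}
There are $\eta_0,C>0$ such that, if a word $g=s_n\cdots s_1$ and a compact interval $J$ satisfy $|g_i(J)|\le\eta_0$ for $i<n$, then $g|_J=M\chi$, where $M$ is M\"obius and $\chi$ is a diffeomorphism of $J$ with
\[
\var(\chi;J)\le C\sum_{i<n}|g_i(J)|^{1+\tau}.
\]
\end{lem}

\begin{proof}
Consider one generator $s$. Let $M$ be the M\"obius map with the same $2$-jet as $s$ at an endpoint of $J$. Then $N(M^{-1}s)$ vanishes at that endpoint and is uniformly $\tau$-H\"older, so $\var(M^{-1}s;J)\le C|J|^{1+\tau}$. After composing $M$ with an affine map, $M^{-1}s$ preserves $J$.

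In general, write $s_i=M_i\chi_i$ on $g_{i-1}(J)$ and put $P_i=M_i\cdots M_1$. Then $g=P_n\chi$, where $\chi$ is the product of the maps $P_{i-1}^{-1}\chi_iP_{i-1}$. Apply Lemma \ref{l:conj} to each factor.
\end{proof}

\subsection{Elements close to the identity}

Call $G$ \emph{fully expanding} if $\Lambda=\T$ and $\NE=\emptyset$. When $\NE\neq\emptyset$, fix $x_0\in\NE$. Elements fixing $x_0$ have derivative $1$ there, so $u(g(x_0))=g'(x_0)$ defines a function on the orbit of $x_0$. It satisfies
\[
0<u\le1,\qquad u(g(y))=g'(y)u(y).
\]
A hyperbolic point $z$ is not in this orbit. At a point $y$ near $z$, some element fixing $z$ has derivative at least $c/|y-z|$. Hence
\begin{equation}\label{e:u}
u(y)\le C_z|y-z|.
\end{equation}

\begin{lem}\label{l:slow}
Assume that $G$ is not fully expanding.
\begin{enumerate}[\rm(1)]
\item For every $\eta>0$ there is $\delta>0$ such that no $f\in G$ satisfies $0<\Delta_f\le\delta$ and $\var(f;I)\le1$ on an open interval $I$ that meets $\Lambda$ and has length at least $\eta$.
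\item All rotation numbers in $G$ are rational.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Iterating $f^{\pm1}$ on a point of $\Lambda\cap I$ shows that $\Lambda$ meets every subinterval of $I$ of length $2\delta$. If $\Lambda$ is a Cantor set, this is impossible for small $\delta$, whatever the value of $\var(f;I)$.

Otherwise $\Lambda=\T$ and $u$ is defined. Choose a point $y$ of the orbit of $x_0$ and a hyperbolic point $z$ in the middle third of $I$, from finite sets depending only on $\eta$. Some iterate $y'=f^k(y)$ lies between $z$ and $f(z)$, so $\Delta_f(y')\ge c\Delta_f(z)\ge c|y'-z|$. By \eqref{e:transport}, $u(y')\ge c\,u(y)|y'-z|/\delta$. This contradicts \eqref{e:u} for small $\delta$.

(2) Let $f$ have irrational rotation number, with continued fraction denominators $q_n$. By Denjoy's theorem $\Lambda=\T$, so $u$ is defined. Let $I_n$ be the short interval between $x_0$ and $f^{q_n}(x_0)$. The intervals $f^j(I_n)$, $0\le j<q_{n+1}$, and $f^j(I_{n+1})$, $0\le j<q_n$, tile the circle, and $f^j$ has uniformly bounded distortion in each case. If the tile $f^j(I_m)$ contains a given hyperbolic point $z$, then $u(f^j(x_0))\ge c|f^j(x_0)-z|/|I_m|$. This contradicts \eqref{e:u} as $n\to\infty$.
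\end{proof}

\begin{dfn}
An \emph{$\eps$-bump} is a pair $(f,J)$, where $J$ is a compact interval whose interior meets $\Lambda$, and $f\in G$ fixes the endpoints of $J$, fixes no interior point, and satisfies $\var(f;J)\le\eps$.
\end{dfn}

For $\eps\le1$, an $\eps$-bump satisfies $\Delta_f(x)\le2\eps\dist(x,\partial J)$, and $(f^{-1},J)$ is an $\eps$-bump too. The next lemma adapts Duminy's argument on groups generated by elements close to rotations (see \cite[\S3.3]{Navas}). Put $\eps_1=1/100$.

\begin{lem}\label{l:duminy}
Assume $\NE\ne\emptyset$. If $(h,I)$ and $(f,J)$ are $\eps_1$-bumps with $1/2\le|I|/|J|\le2$, then $I$ and $J$ are equal or have disjoint interiors.
\end{lem}

\begin{proof}
If not, we may assume by symmetry that the left endpoint $p$ of $J$ is interior to $I$, and that $h$ and $f$ move points to the right. Put $q=h(p)$ and $D=(q,f(q)]$. We have $q-p\le2\eps_1\dist(p,\partial I)$, so $q\in\operatorname{int}J$ and $|D|\le2\eps_1(q-p)$. Thus $D\subset I\cap J$. Being a fundamental domain for $f$, the interval $D$ meets the orbit of $x_0$.

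Let $y\in D$ be in this orbit. Then $y_1=h^{-1}(y)$ lies in $(p,p+2|D|]$, so $\Delta_f(y_1)\le4\eps_1|D|$. Some iterate $y_2=f^k(y_1)$ lies in $D$, where $\Delta_f\ge|D|/2$. By \eqref{e:transport},
\[
u(y_2)\ge\frac{e^{-2\eps_1}}{8\eps_1}\,u(y)\ge2u(y).
\]
So $u$ is unbounded, a contradiction.
\end{proof}

\begin{prop}\label{p:bump}
If $G$ is BV-discrete or is not fully expanding, then it has no $\eps$-bump for $\eps$ small enough.
\end{prop}

\begin{proof}
Let $(f,J)$ be an $\eps$-bump.

\emph{First case: $\NE\ne\emptyset$.} The interior of $J$ meets the orbit of a fixed hyperbolic point. So if $\eta\le\eta_0$ is small, independently of $J$, some image of $J$ has length at least $\eta$. Let $g=s_n\cdots s_1$ be a shortest word achieving this. The intervals $J_i=g_i(J)$ are distinct, and $|J_i|<\eta$ for $i<n$.

We show by induction that $(g_jfg_j^{-1},J_j)$ is an $\eps_1$-bump for all $j\le n$. If this holds for $i<j$, then by Lemma \ref{l:duminy} at most $1/s$ of these $J_i$ have length in $[s,2s]$. Summing over dyadic $s$ gives $\sum_{i<j}|J_i|^{1+\tau}\le C\eta^\tau$. By Lemma \ref{l:mobius}, $g_j|_J=M\chi$ with $\var(\chi;J)\le C\eta^\tau$. By Lemma \ref{l:conj},
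\[
\var(g_jfg_j^{-1};J_j)\le C(\eps+\eta^\tau).
\]
This is at most $\eps_1$ if $\eta$ is fixed small enough and $\eps$ is small.

Take $j=n$. Since $\chi$ is uniformly bi-Lipschitz, $\chi f\chi^{-1}$ moves each $x$ by at most $C\eps\dist(x,\partial J)$. It therefore moves points by at most $C\eps$ in the hyperbolic metric of the interior of $J$. As $M$ is an isometry between hyperbolic metrics, $gfg^{-1}$ moves the points of $J_n$ by at most $C\eps$. For small $\eps$ this contradicts Lemma \ref{l:slow}(1).

\emph{Second case: $\NE=\emptyset$.} By compactness there are $\eta>0$, $\lambda>1$ and finitely many elements, which we add to the generators, such that on each interval meeting $\Lambda$ and shorter than $\eta$, one of them has derivative at least $\lambda$. Composing them, we find $g$ with $|g(J)|\ge\eta$ and $\sigma(g^{-1},\cdot)\le C$ on $g(J)$. Then $gfg^{-1}$ moves the points of $g(J)$ by at most $C\eps$. If $\Lambda$ is a Cantor set, we conclude as in the first paragraph of the proof of Lemma \ref{l:slow}.

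Otherwise $G$ is fully expanding, hence BV-discrete. The interval $g(J)$ contains a member $W$ of a fixed finite family of compact intervals, and $g^{-1}$ belongs to a fixed tame family on $W$. Given $K$, for small $\eps$ the distinct elements $f^kg^{-1}$, $0\le k\le K$, are $K\eps$-close to this family. They send $W$ to intervals that meet $g^{-1}(W)$ and have almost the same length. For large $K$ this contradicts Lemma \ref{l:count}.
\end{proof}

\begin{cor}\label{c:discrete}
If $G$ is not fully expanding, it is discrete on $\Lambda$.
\end{cor}

\begin{proof}
Let $\|g\|_J$ be small, and suppose that $g$ moves a point of $\Lambda\cap J'$. Consider the component of $\{x\in J\mid g(x)\neq x\}$ containing that point. If it reaches $\partial J$, it contradicts Lemma \ref{l:slow}(1). If not, it contradicts Proposition \ref{p:bump}.
\end{proof}

\subsection{Proof of Theorem \ref{t:E}}

A finitely generated $C^2$ group with a minimal Cantor set is non-elementary, by Denjoy's theorem. So Theorem \ref{t:E} is contained in the following statement.

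\begin{prop}\label{p:cyclic}
Assume that $G$ is BV-discrete or is not fully expanding. If $\Lambda$ accumulates on $x$ from the right, the group $\Gamma$ of right germs at $x$ of the maps $g|_\Lambda$, $g(x)=x$, is trivial or infinite cyclic. If $G$ is BV-discrete, the stabilizer of each point of $\Lambda$ is trivial or infinite cyclic.
\end{prop}

\begin{proof}
Suppose that the fixed points of $g$ accumulate on $x$ from the right. By Proposition \ref{p:bump}, the intervals between them that are close to $x$ miss $\Lambda$, so $g$ is trivial in $\Gamma$. Comparison of germs is therefore a bi-invariant total order on $\Gamma$. It suffices to show that the set $\{h\in\Gamma\mid f\le h\le\id\}$ is finite for each $f<\id$.

Choose $b$ with $f(y)<y$ on $(x,b]$. Put $J=[f^3(b),b]$ and $J'=[f^2(b),f(b)]$, and pick $y\in\Lambda\cap J'$. The family $\{f^m\}_{m\ge0}$ is tame on $J$, because $\sum_m|f^m(J)|<\infty$. Let $h_1,\dots,h_K\in G$ represent germs between $f$ and $\id$; then $f'(x)\le h_i'(x)\le1$. For large $m$, the maps $h_if^m$ are arbitrarily close to our tame family. The interval $h_if^m(J)$ has length between $\frac12f'(x)|f^m(J)|$ and $2|f^m(J)|$, and meets $f^m(J)$ at $h_if^m(y)$.

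The group is discrete on $\Lambda$, so Lemma \ref{l:count} applies. If $K$ exceeds a bound depending only on $f$, then for every large $m$ two of the $h_i$ agree at $f^m(y)$. Some pair does so for infinitely many $m$, and then represents a single element of $\Gamma$.

For the last assertion, $\Lambda$ accumulates on each of its points from at least one side, and the stabilizer embeds in the corresponding group of germs by Lemma \ref{l:notions}.
\end{proof}

\section{One-ended groups and projective structures}\label{s:oneend}

The edges of the Cayley graph join $g$ to $sg$, for $s$ a generator. An infinite group is one-ended if, after removing any finite set, all but finitely many vertices lie in a single component. The aim of this section is the following.

\begin{thm}\label{t:oneend}
Let $r>2$ and let $G\subset\Diff^r_+(\T)$ be non-elementary and BV-discrete. If $G$ contains a non-elementary one-ended subgroup $H$, then $G$ is $C^r$ conjugate to a cocompact lattice in some $\PSL^{(k)}(2,\R)$.
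\end{thm}

We include generators of $H$ among those of $G$. We fix $\gamma\in H$ with an attracting hyperbolic fixed point $z_0$ in the minimal set of $H$.

\subsection{Minimality}

The first step is in the spirit of the results of Duminy and Ghys on ends \cite{euler}.

\begin{lem}
The group $H$ acts minimally.
\end{lem}

\begin{proof}
Suppose that its minimal set is a Cantor set. For $g\in H$, let $L(g)$ be the infimum of $\sigma(w,z_0)$ over the words $w$ representing $g$. Then $L(sg)\le L(g)+g'(z_0)$ for each generator $s$. Moreover $R=\sup_{m\ge0}L(\gamma^m)$ is finite, while $L(\gamma^{-m})\to\infty$.

The set $P=\{g\in H\mid L(g)<R+2\}$ is tame on an interval $J$ around $z_0$, and $J$ contains a gap $I$. For $g\in P$, the numbers $g'(z_0)$, $|g(J)|$ and $|g(I)|$ are comparable. By Lemma \ref{l:count}, boundedly many elements of $P$ send $I$ to any given gap. Hence $\sum_{g\in P}g'(z_0)<\infty$.

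Remove a finite subset of $P$ so that the remaining sum is less than $1$. A simple path that starts at $\gamma^m$ and avoids this subset stays in $\{L<R+1\}$. For large $m$ it cannot reach $\gamma^{-m}$, so $H$ is not one-ended.
\end{proof}

\subsection{Comparing linearizing coordinates}

Let $W$ be a compact interval in the basin of $z_0$, and let $\varphi$ be a linearizing coordinate for $\gamma$. For a hyperbolic point $z$ of $G$, let $f_z$ be the generator of its stabilizer with $f_z'(z)<1$ (Proposition \ref{p:cyclic}). Let $B_z$ be its basin and $\varphi_z\colon B_z\to\R$ a linearizing coordinate.

If $z$ is an endpoint of a compact interval $J\subset W$, denote by $J_z$ the component of $J\cap B_z$ containing $z$; thus $f_z(J_z)\subset J_z$. We say that $z$ is \emph{adapted to $J$} if, on $J_z$, the coordinate $\varphi$ is a M\"obius function of $\varphi_z$.

\begin{prop}\label{p:adapted}
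If the endpoints of $J=[z_1,z_2]\subset W$ are hyperbolic points, then at least one of them is adapted to $J$.
\end{prop}

\begin{proof}
Write $f_i=f_{z_i}$. Choose $\beta\in H$ with a repelling hyperbolic fixed point in the interior of $J$, so that $\inf_{m\ge0}|\beta^m(J)|>0$. Since $H$ is one-ended, for each $n$ there is a simple path $g_0,g_1,\dots$ from $\gamma^m$ to $\beta^m$, for some $m\ge n$, that avoids the ball of radius $n$ about the identity. We omit the dependence on $n$ from the notation.

Given a small $\eta>0$, let $\ell$ be the first index such that
\begin{equation}\label{e:stop}
|g_\ell(J)|\ge\eta,\quad\text{or}\quad g_\ell(z_i)=g_j(z_i)\ \text{ for some }j<\ell\text{ and }i\in\{1,2\}.
\end{equation}

\begin{claim}
There is $C$ such that the following holds for all small $\eta$.
\begin{enumerate}[\rm(a)]
\item For each $s$, at most $C/s$ indices $j<\ell$ satisfy $s\le|g_j(J)|\le2s$.
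\item If $|g_\ell(J)|\ge\eta$, then $g_\ell=hf_i^{-k}$ for some $i$ and $k$, with $h$ in a finite set independent of $n$.
\item For each compact interval $J'\subset\operatorname{int}J$, we have $\max_{j\le\ell}|g_j(J')|\to0$ as $n\to\infty$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
Fix compact intervals $I_i\subset J_{z_i}$ with endpoint $z_i$. The maps $\psi=\gamma^mf_i^k$, for $m,k\ge0$, form a tame family on $I_i$. So do the maps $M\psi$, where $M$ is a M\"obius map whose pole is at distance at least $|\psi(I_i)|$ from $\psi(I_i)$. Call the latter family $\mathcal T_i$.

Suppose that $g\in G$ has the form $M\chi\gamma^m$ on $J$, where $M$ is M\"obius and $\chi$ is a diffeomorphism of $\gamma^m(J)$ with $\var(\chi;\gamma^m(J))\le\theta\le1$. Put $D=|\gamma^m(J)|$. Let $p$ be the pole of $M$, let $\gamma^m(z_i)$ be the endpoint of $\gamma^m(J)$ nearest to $p$, and let $d\in(0,\infty]$ be their distance. Take the least $k\ge0$ for which $\psi=\gamma^mf_i^k$ satisfies $|\psi(I_i)|\le d$. Then $|\psi(I_i)|\ge c\min(d,D)$.

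We have $NM(t)=-2/(t-p)$. On $\psi(I_i)$ we have $|\chi'-1|\le2\theta$ and $\Delta_\chi\le2\theta d$. Hence $gf_i^k=M\chi\psi$ is $C\theta$-close to $M\psi\in\mathcal T_i$. Since $M'(t)$ is proportional to $(t-p)^{-2}$, integration gives
\begin{equation}\label{e:sizes}
c|g(J)|\le|gf_i^k(I_i)|\le|g(J)|,\qquad |g(J')|\le C_{J'}\,d/D.
\end{equation}
Fix $\theta$ so small that Lemma \ref{l:count} applies to the maps $C\theta$-close to $\mathcal T_1$ or $\mathcal T_2$.

We show by induction that every $g_j$, $j\le\ell$, has the above form. Assume this for the indices smaller than $j$. Among them, those associated with the same $i$ give distinct elements $gf_i^k$, because the images of $z_i$ are distinct before time $\ell$. By Lemma \ref{l:count} and \eqref{e:sizes}, at most $C/s$ of these indices have image of $J$ of length in $[s,2s]$. All these lengths are less than $\eta$, so the sum of their $(1+\tau)$-th powers is at most $C\eta^\tau$. For small $\eta$, Lemma \ref{l:mobius} applied on $\gamma^m(J)$ shows that $g_j$ has the required form. This proves (a).

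By Lemma \ref{l:count} and \eqref{e:sizes}, a lower bound on $|g_j(J)|$ confines $g_jf_i^k$ to a finite set. This gives (b). A lower bound on $|g_j(J')|$ also bounds $d/D$ from below, hence $k$ from above. It therefore confines $g_j$ itself to a finite set, which the path avoids for large $n$. This gives (c).
\end{proof}

For a quadruple $\mathbf x=(x_1<x_2<x_3<x_4)$, write
\[
[\mathbf x]=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.
\]
A map $h$ changes $\log[\mathbf x]$ by at most $2\var(h;[x_1,x_4])$. Consequently, as $m\to\infty$, the ratio $[\gamma^m\mathbf x]/[\varphi\mathbf x]$ tends to $1$ uniformly over quadruples in $J$. Likewise $[\varphi f_i^k\mathbf x]\to[\varphi_{z_i}\mathbf x]$ as $k\to\infty$, for quadruples in $J_{z_i}$. A map that preserves cross-ratios is M\"obius. So $z_i$ is adapted to $J$ as soon as there are integers $k_n\ge1$ with
\begin{equation}\label{e:goal}
[\varphi f_i^{k_n}\mathbf x]\longrightarrow[\varphi\mathbf x]\quad\text{for all quadruples in }\operatorname{int}J_{z_i}.
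\end{equation}
Indeed, this is immediate if $k_n$ is unbounded. Otherwise $[\varphi f_i^k\mathbf x]=[\varphi\mathbf x]$ for some fixed $k\geq 1$, and we iterate.

\emph{First case: for some small $\eta$, we have $|g_\ell(J)|\ge\eta$ for infinitely many $n$.} By (b), along a subsequence, $i$ and $h$ are constant, and $g_\ell f_i=(hf_ih^{-1})g_\ell$. For a compact interval $J'\subset\operatorname{int}J$, items (a) and (c) give
\[
\sum_{j<\ell}|g_j(J')|^{1+\tau}\le\max_{j<\ell}|g_j(J')|^{\tau/2}\sum_{j<\ell}|g_j(J)|^{1+\tau/2}\longrightarrow0.
\]
By Lemma \ref{l:mobius}, $[g_\ell\mathbf x]\to[\varphi\mathbf x]$ and $[g_\ell f_i\mathbf x]\to[\varphi f_i\mathbf x]$ for quadruples in $\operatorname{int}J_{z_i}$. The quadruple $g_\ell f_i\mathbf x$ is the image of $g_\ell\mathbf x$ under a fixed diffeomorphism, and the diameter of $g_\ell\mathbf x$ tends to $0$ by (c). So the two limits agree, which is \eqref{e:goal} with $k_n=1$.

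\emph{Second case: for every small $\eta$, we have $|g_\ell(J)|<\eta$ for all large $n$.} We can then let $\eta=\eta_n$ tend to $0$ so slowly that the second alternative of \eqref{e:stop} occurs for all large $n$. Along a subsequence, $i$ is constant. The elements $g_j$ and $g_\ell$ are distinct and agree at $z_i$. In some order, they are thus of the form $g$ and $gf_i^{k_n}$, with $k_n\ge1$. By (a) and Lemma \ref{l:mobius}, for each of the two elements the cross-ratio of the image of $\mathbf x$ is $(1+o(1))[\varphi\mathbf x]$, \emph{uniformly} over quadruples in $J$. Computing $[gf_i^{k_n}\mathbf x]$ in two ways gives \eqref{e:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{t:oneend}}

Take open intervals $I<I'$ in $W$, at distance $\rho>0$ from each other. Suppose that some hyperbolic point $z_1\in I$ is not adapted to $[z_1,z_1+\rho]$. By Proposition \ref{p:adapted}, every hyperbolic point $z\in I'$ is then adapted to $[z_1,z]$, hence to $[z-\rho,z]$. After reversing the orientation if necessary, we may therefore assume that every hyperbolic point $z\in I$ is adapted to $[z,z+\rho]$.

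Let $g\in G$ and $x\in I\cap g^{-1}(I)$. Choose $(a,b)\ni x$ such that $[a,b]$ and $g([a,b])$ lie in $I$ and are shorter than $\rho$. Take $h\in G$ with $h(z_0)\in(a,x)$. For large $m$, the map $h\gamma^m$ contracts $W$ into $(a,x)$. This gives a hyperbolic point $z\in(a,x)$ with $W\subset B_z$. On $[z,b]$, the map $\varphi$ is a M\"obius function of $\varphi_z$, and $\varphi\circ g$ is a M\"obius function of $\varphi_{g(z)}\circ g$. The latter linearizes $f_z$, so it is a multiple of $\varphi_z$. Hence $\varphi g\varphi^{-1}$ is M\"obius near $\varphi(x)$.

By minimality, the charts $\varphi\circ g$ on $g^{-1}(I)$ thus form a $G$-invariant projective atlas of class $C^r$. Let $\mathcal D\colon\R\to\R\mathrm P^1$ be its developing map, with $\mathcal D(x+1)=A\mathcal D(x)$. If $z$ is a hyperbolic point, the lift of $f_z$ fixing $z$ induces a hyperbolic M\"obius map that commutes with $A$. So $A$ fixes its attracting point $\mathcal D(z)$. Hyperbolic points are dense, hence $A=\id$.

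It follows that $\mathcal D$ induces a covering $\T\to\R\mathrm P^1$ of some degree $k$. Its lift to the $k$-fold cover is a $C^r$ conjugacy from $G$ to a subgroup of $\PSL^{(k)}(2,\R)$. This subgroup is discrete because $G$ is BV-discrete. If it were not cocompact it would be virtually free, and could not contain $H$.\qed

\section{Ping-pong for free groups of class \texorpdfstring{$C^2$}{C2}}\label{s:free}

Here $F\subset\Diff^2_+(\T)$ is a non-elementary, BV-discrete free group, and $S$ consists of a basis and its inverses. Elements are identified with reduced words. Let $\partial F$ be the space of infinite reduced words $\xi=\cdots s_2s_1$. An element $h$ acts on it by sending $\xi$ to the reduced form of $\xi h^{-1}$, and this action is minimal.

As in \cite{DKN18}, we sort the points of $\Lambda$ by the directions in which sums of derivatives stay bounded. The commutator arguments of \cite{DKN18} are not needed.

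\subsection{From the circle to the boundary}

For $x\in\Lambda$, put
\[
\Omega(x)=\left\{\xi\in\partial F\,\middle|\,\sup_{g\text{ begins with }w}\sigma(g,x)=\infty\ \text{ for every prefix }w\text{ of }\xi\right\}.
\]
By Lemma \ref{l:schwartz}, the graph of $\Omega$ is closed in $\Lambda\times\partial F$. The chain rule gives $\Omega(h(x))=h\,\Omega(x)$. Also $\Omega(x)\ne\emptyset$. Otherwise, by compactness of $\partial F$ and Lemma \ref{l:schwartz}, all derivatives would be uniformly bounded near $x$, although there are hyperbolic points nearby.

\begin{lem}\label{l:contract}
For each $x\in\Lambda$, every reduced word has extensions with arbitrarily small derivative at $x$.
\end{lem}

\begin{proof}
Given $y\in\Lambda$ and $t\in S$, it is enough to find words that do not begin with $t$ and have arbitrarily small derivative at $y$. Let $\gamma$ have an attracting hyperbolic fixed point in $\Lambda$. Let $E\subset F$ be a finite set such that each point is sent into its basin by some $k\in E$. The reduced forms of $\gamma^mk$ converge to an infinite word $\xi_k$. Choose $h\neq\id$, not beginning with $t$, such that $h^{-1}$ is a prefix of no $\xi_k$. Choose $k\in E$ sending $h(y)$ into the basin. For large $m$, the reduced form of $\gamma^mkh$ begins with the first letter of $h$, and its derivative at $y$ tends to $0$.
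\end{proof}

The next proof is a variant of the ``growing trees'' argument of \cite{DKN18}.

\begin{lem}\label{l:notall}
There is $x\in\Lambda$ with $\Omega(x)\ne\partial F$.
\end{lem}

\begin{proof}
Suppose not, and let $\lambda>1$ bound the derivatives of the generators. Call a set of words \emph{independent} if none is a prefix of another.

Fix $x\in\Lambda$ and a non-empty word $w$. Take an extension $g=s_n\cdots s_1$ with $\sigma(g,x)\ge\sigma(w,x)+\lambda$. For each $i$ from the length of $w$ to $n-1$, choose a letter $t_i\notin\{s_{i+1},s_i^{-1}\}$. The words $t_ig_i$ are independent, and their derivatives at $x$ add up to at least $1$. By Lemma \ref{l:contract}, we can replace each one with derivative at least $1/2$ by an extension with derivative in $[1/(2\lambda),1/2)$. The sum is then at least $1/(2\lambda)$.

Do this for more than $4\lambda$ words $w$ of equal length beginning with a given letter $s$. We obtain a finite independent set $A(x,s)$ of words beginning with $s$, such that
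\[
\max_{g\in A(x,s)}g'(x)<\tfrac12,\qquad\sum_{g\in A(x,s)}g'(x)>2.
\]
These are open conditions on $x$, so finitely many such sets serve for all of $\Lambda$.

Fix $x$. Let $A_1$ be any $A(x,s)$, and let $A_{m+1}$ consist of the words $hg$, where $g\in A_m$ ends with $t$ and $h\in A(g(x),t)$. These words are reduced and independent, and $\sum_{A_m}g'(x)>2^m$. Each block contracts by half, so $\sigma(g,x)$ is bounded on $\bigcup_m A_m$, and this family is tame near $x$. For $g\in A_m$ we have $e^{-Cm}\le g'(x)\le1$. By Lemma \ref{l:count}, each dyadic range of derivatives contributes at most $C$ to the sum. Hence $2^m\le Cm$, which fails for large $m$.
\end{proof}

\begin{lem}\label{l:single}
There is $z\in\Lambda$ such that $\Omega(z)$ is a single point.
\end{lem}

\begin{proof}
By Lemmas \ref{l:notall} and \ref{l:schwartz}, there are a word $w$ and a compact interval $J$ around a point of $\Lambda$ on which $\sigma(g,\cdot)$ is bounded for all $g$ beginning with $w$. By Lemma \ref{l:contract}, some long such $g$ have arbitrarily small derivative on $J$. Composing with an element $k$ from a fixed finite set, we get $f=kg$ contracting $J$ into itself. Its fixed point $z$ lies in $\Lambda$.

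If $g$ is long enough, the infinite word $\lim f^m$ begins with $w$, so it is not in $\Omega(z)$. It is one of the two fixed points of $f$ in $\partial F$, and every non-constant $\langle f\rangle$-orbit accumulates on both. Since $\Omega(z)$ is closed and $f$-invariant, it consists of the other fixed point.
\end{proof}

\subsection{Finitely many intervals}

The \emph{class} of $x\in\T$ is the closed gap of $\Lambda$ containing $x$ if there is one, and $\{x\}$ otherwise. Let $\bO(x)$ be the union of the sets $\Omega(y)$ over the points $y\in\Lambda$ in the class of $x$. Then $\bO$ is equivariant and has closed graph. Define
\[
U_s=\{x\in\T\mid\text{all words in }\bO(x)\text{ begin with }s\},\qquad K=\T\setminus\bigcup_{s\in S}U_s.
\]
The sets $U_s$ are disjoint open unions of classes, and $t(U_s)\subset U_{t^{-1}}$ for $t\ne s$. By Lemma \ref{l:single} and minimality of the actions on $\Lambda$ and $\partial F$, they are non-empty and $K\cap\Lambda$ is nowhere dense in $\Lambda$.

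\begin{prop}\label{p:finite}
The set $K$ is a finite union of classes. For every component $I=(a,b)$ of its complement, there are $f_a,f_b\in F$ fixing $a$ and $b$ respectively, such that $f_a^m(I)$ shrinks to $a$ and $f_b^m(I)$ shrinks to $b$.
\end{prop}

\begin{proof}
We study first returns to $I$, in the manner of Ma\~n\'e \cite{Mane}. Let $I\subset U_s$. Let $[a',a]$ and $[b,b']$ be the classes of its endpoints, and put $I^+=[a',b']$. Call a word \emph{admissible} if it does not begin with $s$. By the definition of $U_s$, the sums $\sigma(g,\cdot)$ over admissible words are uniformly bounded on compact subsets of $I\cap\Lambda$. They are unbounded on $\{a',a\}$, because $a\in K$.

If $g=s_n\cdots s_1$ is admissible, then $g(U_s)$ is the set of $x$ such that the first letters of every word in $\bO(x)$ are $s_n^{-1},\dots,s_1^{-1},s$, in this order. Suppose that $g_i(I)$ meets $g_j(I)$, with $i<j$. Then the list of letters for $g_i$ is an initial part of the list for $g_j$. Hence $g_j=g_ig_{j-i}$ and $g_j(U_s)\subset g_i(U_s)$, and by connectedness $g_{j-i}(I)\subset I$.

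A \emph{return} is a non-empty admissible word $h$ with $h(I)\subset I$, no shorter non-empty prefix of which has this property. A return ends with $s^{-1}$, so what follows it in a reduced word is admissible. The argument just given shows that distinct returns have disjoint images of $I$. It also shows that if $h$ is a return, or an admissible word with no return as a prefix, then the images of $I$ under the proper prefixes of $h$ are disjoint. The corresponding images of $I^+$ have total length at most $3$. By \eqref{e:var}, on $I^+$ we get
\begin{equation}\label{e:return}
\sigma(h,\cdot)\le C/|I|,\qquad h'\le C|h(I)|/|I|.
\end{equation}
At most one return fixes $a$; call it $f_a$ if it exists. Define $f_b$ in the same way.

\begin{claim1}\label{cl:shrink}
If $f_a$ exists, then $f_a^m(I)$ shrinks to $a$. In particular $f_a\ne f_b$.
\end{claim1}

\begin{proof}[Proof of Claim]
Otherwise $\bigcap_mf_a^m(I)$ contains an open interval meeting $\Lambda$. On this interval, $\bO$ is the single word $\lim f_a^{-m}$. Finitely many images of the interval cover the circle, so $\partial F$ has a finite invariant subset. This is absurd.
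\end{proof}

\begin{claim1}\label{cl:neutral}
The return $f_a$ exists, and has derivative $1$ at some point of $[a',a]$.
\end{claim1}

\begin{proof}[Proof of Claim]
Suppose not. By Claim \ref{cl:shrink} and the mean value theorem, either $f_a$ does not exist, or $a'=a$ and $f_a'(a)<1$. Put $E=\Lambda\cap[a',f_b(a)]$ if $f_b$ exists, and $E=\Lambda\cap I^+$ if it does not. Every return other than $f_b$ maps $E$ into $E$. By \eqref{e:return}, all but finitely many returns have derivative at most $1/2$ on $I^+$. A point of the finite set $E\setminus I$ is sent into $I$ by every return, except that $f_a$ may fix $a$ with derivative less than $1$.

By continuity, there are $\kappa<1$ and a compact set $Z\subset I\cap\Lambda$ such that each $y\in E\setminus Z$ and each return $h$ satisfy
\[
h(y)\in Z,\qquad\text{or}\qquad h(y)\in E\ \text{ and }\ h'(y)\le\kappa.
\]
Let $M_n$ be the maximum of $\sigma(g,y)$ over $y\in E$ and admissible words $g$ of length at most $n$. If $g=\tilde gh$ begins with a return $h$, then $\sigma(g,y)=\sigma(h,y)+h'(y)\sigma(\tilde g,h(y))$. The sums are bounded on $Z$, so \eqref{e:return} gives $M_n\le C+\kappa M_n$, with $C$ independent of $n$. The sums are then bounded on $\{a',a\}$, a contradiction.
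\end{proof}

Both claims hold for $b$ by symmetry. It remains to bound the number of components. Let $\Phi$ be the map that sends the left endpoint of a component of $U_t$ to its image under $t$. Write $f_a=s_n\cdots s_1$, with prefixes $g_i$, and let $I_i$ be the component of $\T\setminus K$ containing $g_i(I)$. The point $g_i(a)$ is the left endpoint of $I_i$. Indeed, if it were interior, then all its later images would lie outside $K$, including $g_n(a)=a$.

So the left endpoints of $I_0,\dots,I_{n-1}$ form the $\Phi$-orbit of $a$, which is periodic. They are distinct, because the intervals $g_i(I)$ are disjoint. The components are thus partitioned into finite cycles, and by \eqref{e:var}
\[
\var(f_a;I^+)\le C\sum_{i<n}|I_i^+|.
\]
The sum of $|I^+|$ over all components is at most $3$. Therefore $\var(f_a;I^+)<\log2$ for all but finitely many $I$, and the same holds for $f_b$. For such an $I$, Claim \ref{cl:neutral} gives $|f_a(I)|>|I|/2$ and $|f_b(I)|>|I|/2$. This is impossible, since these are disjoint subintervals of $I$.

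Hence $K$ has finitely many components. Each is a single class, because $K\cap\Lambda$ is nowhere dense in $\Lambda$.
\end{proof}

\subsection{Dynamical consequences}

\begin{cor}\label{c:dyn}
The group $F$ has property $(\star)$. If $\Lambda=\T$, it is Lebesgue ergodic. Otherwise $\Lambda$ has measure zero and finitely many orbits of gaps.
\end{cor}

\begin{proof}
Let $x\in\Lambda$ be outside the countable set $F(K)\cap\Lambda$, and iterate the map that equals $s$ on $U_s$. On $f_a(I)$, some iterate of this map equals $f_a^{-1}$, and similarly for $b$. So the orbit of $x$ visits infinitely often the compact set
\[
Z=\Lambda\cap\bigcup_{I=(a,b)}[f_a^2(b),f_b^2(a)]\subset\T\setminus K.
\]
The letters applied form a reduced word. Inverting its prefixes, we write $x=g_n(y_n)$, with $y_n\in Z$ and the $g_n$ distinct and admissible for the component containing $y_n$. The sums $\sigma(g_n,y_n)$ are bounded. Along a subsequence $y_n\to y$, and the $g_n$ are tame on $W=[y-\rho,y+\rho]$, where $\rho$ does not depend on $x$. By Lemma \ref{l:count}, the intervals $g_n(W)\ni x$ shrink to $x$.

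In particular $x\notin\NE$, so property $(\star)$ follows from Proposition \ref{p:finite}. Let $A\subset\Lambda$ be an invariant set of positive measure, and take for $x$ a density point of $A$. By bounded distortion, $A$ has full measure in $W$, hence in $\T$. This proves the two statements on measure.

Finally, if $x$ is an endpoint of a gap, then for large $n$ the image of this gap under $g_n^{-1}$ contains a component of $W\setminus\{y_n\}$. So every orbit of gaps has a member that lies in $K$ or has length at least $\rho/2$.
\end{proof}

\section{Markings and proofs of the main results}\label{s:proofs}

\subsection{From free to virtually free groups}

We follow the scheme of \cite{I}, which transfers to the circle the partition of the tree into branches. The labels (IF 1--11) and (PPP 1--3) refer to Definitions 5.1 and 6.3 of that paper.

\begin{prop}\label{p:marking}
A non-elementary, BV-discrete, virtually free group $G\subset\Diff^2_+(\T)$ has a proper ping-pong partition for every marking.
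\end{prop}

\begin{proof}
Let $X$ be the tree, with the action written on the left, and let $T$ be the fundamental domain. Let $F\subset G$ be free of finite index. It is non-elementary and BV-discrete, and has the same minimal set as $G$. Sending an infinite word with prefixes $g_i$ to $\lim g_i^{-1}(v)$, for any vertex $v$, identifies $\partial F$ with $\partial X$ equivariantly.

We first make $\Omega$ equivariant under $G$. Consider the pairs $(z,h^+)$, where $z\in\Lambda$ is an attracting hyperbolic fixed point of $h\in G$, and $h^+\in\partial X$ is the attracting end of $h$. Their closure is the graph of a $G$-equivariant set-valued map $\Omega_G$ on $\Lambda$, with non-empty values. A power of $h$ lies in $F$ and $(h^{-m})'(z)\to\infty$, so $h^+\in\Omega(z)$. Hence $\Omega_G\subset\Omega$.

Define $\bO_G$ by taking unions over classes, as before. For a clopen set $Y\subset\partial X$, put
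\[
U(Y)=\{x\in\T\mid\bO_G(x)\subset Y\}.
\]
This is an open union of classes, and $g(U(Y))=U(g(Y))$. It meets $\Lambda$ if $Y\ne\emptyset$, by Lemma \ref{l:single}. Membership in a finite clopen partition $\{Y_c\}$ of $\partial X$ is decided by a bounded number of first letters. So the complement of $\bigcup_cU(Y_c)$ lies in finitely many $F$-images of $K$. By Proposition \ref{p:finite}, it is a finite union of classes.

Apply this to $Y_c=\partial X_c$, where the $X_c$ are the components of $X\setminus T$. Group the sets $U(Y_c)$ into atoms $U_v^e$ and $V_s$, in the way the $X_c$ are grouped in \cite[\S5.5]{I}. Then (PPP 2) holds. By \cite[Proposition 5.16, Remarks 5.15 and 5.17]{I}, the grouped components satisfy the conditions in (PPP 1). By connectedness, each inclusion required there is a collection of inclusions $g(X_c)\subset X_d$. These imply $g(U(Y_c))\subset U(Y_d)$, so (PPP 1) holds on the circle.

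For (PPP 3), let $g$ be one of the preferred generators. Then $g(T)$ contains a vertex at distance at most $1$ from a vertex of $T$. The half-tree $g(X_c)$ avoids this vertex. So either $g(X_c)$ lies in some $X_d$, or $g(Y_c)$ is a union of sets $Y_d$. In the first case $g(U(Y_c))$ lies in an atom. In the second case, each interval and each gap of our partition is contained in $U(g(Y_c))$ or disjoint from it. A component of this open set is therefore one interval of the partition, or a union of consecutive intervals and of the gaps between them. This is (PPP 3).

To obtain properness we refine, as in \cite[Proposition 7.16]{I}. Condition (IF 9) holds because finite subgroups act freely on $\T$, and (IF 11) only concerns virtually cyclic groups. For (IF 10), assume that some $U_v$ is non-empty. Removing from the atoms the images of the gaps under the preferred generators yields a new ping-pong partition \cite[Proposition 6.10]{I}. Every orbit accumulates on all of $\Lambda$. So after finitely many such refinements, some generator $h$ sends a gap $J$ into $U_v$. By \cite[Remark 6.4 and Lemma 6.9]{I}, a generator sends a gap to a gap or into an atom; if the atom lies in $U_w$ the generator is in the vertex group $G_w$, and if it is some $V_s$ the generator is in no vertex group. In particular $h\in G_v$.

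If $h(J)$ avoids the images listed in (IF 10) for $v$, we are done. Otherwise there are an edge $e$ of $T$ issuing from $v$, an element $g\in G_v$ not fixing $e$, and a vertex $w$ beyond $e$, such that $g^{-1}h(J)\subset U_w$. Then $g^{-1}h$ fixes the segment from $v$ to $w$, while $h$ does not fix $e$. Repeat with $(w,g^{-1}h)$ in place of $(v,h)$. At each step the current element fixes the edge by which we arrived and moves the edge by which we leave. The walk never backtracks, so it stops, at a vertex where (IF 10) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Combine Lemma \ref{l:notions} and Proposition \ref{p:marking}.
\end{proof}

\subsection{The dichotomy}

We need one algebraic result, which is related to the theorem of Ghys \cite{euler}.

\begin{thm}[Dinamarca, Escayola, Kim and Koberda {\cite[Theorem 5.1]{DEKK}}]\label{t:DEKK}
A finitely generated subgroup of $\Homeo_+(\T)$ with no finitely generated one-ended subgroup is virtually free.
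\end{thm}

\begin{thm}\label{t:dichotomy}
Let $r>2$ and let $G\subset\Diff^r_+(\T)$ be non-elementary and BV-discrete, with all rotation numbers rational. Then the conclusion of Theorem \ref{t:A} holds.
\end{thm}

\begin{proof}
If $G$ has no finitely generated one-ended subgroup, then Theorem \ref{t:DEKK} and Proposition \ref{p:marking} give case (1).

Let $H$ be such a subgroup, and suppose that it preserves a probability measure. Its rotation numbers are rational, so a subgroup of finite index fixes a point. That subgroup also fixes a point of $\Lambda$: if the first point lies in a gap, take an endpoint. By Proposition \ref{p:cyclic}, $H$ is virtually cyclic, which is false. So $H$ is non-elementary, and Theorem \ref{t:oneend} gives case (2).

The two cases exclude each other, since cocompact lattices are one-ended.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Combine Lemma \ref{l:notions} and Theorem \ref{t:dichotomy}.
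\end{proof}

\begin{rem}
For $r=\omega$, Theorem \ref{t:A} does not depend on Theorem \ref{t:DEKK}. One can apply Theorem \ref{t:oneend} when $G$ has one end, and \cite[Theorem A]{ends} when it has infinitely many.
\end{rem}

\begin{proof}[Proof of Theorem \ref{t:C}]
If $G$ is fully expanding, property $(\star)$ is vacuous and ergodicity is Sullivan's theorem on expanding actions (see \cite[\S3.5]{Navas}). Otherwise $G$ is BV-discrete by Corollary \ref{c:discrete} and Lemma \ref{l:notions}, and its rotation numbers are rational by Lemma \ref{l:slow}. A group in case (2) of Theorem \ref{t:A} is minimal, with unbounded derivatives at every point. So Theorem \ref{t:dichotomy} puts $G$ in case (1). The remaining assertions follow from Corollary \ref{c:dyn}, applied to a free subgroup of finite index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:D}]
Theorem \ref{t:C} covers non-elementary groups. A finitely generated group that acts minimally and preserves a probability measure contains an element with irrational rotation number. That element is ergodic by the theorem of Katok and Herman \cite{Herman}.
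\end{proof}

\section{What is left}\label{s:left}

Two restrictions separate these results from the full conjectures.

The first is the regularity. For $r=2$, the error $s^{1+\tau}$ in Lemma \ref{l:mobius} becomes $s\,\mu(s)$, where $\mu$ is a modulus of continuity of the second derivatives. The bound $C/s$ on the number of intervals then leads to the series $\sum_k\mu(2^{-k})$, which may diverge. In class $C^2$ we obtain only Theorem \ref{t:B} and Corollary \ref{c:dyn}.

The second is topological freeness in Theorem \ref{t:C}. It fails for the smooth actions of Thompson's group $T$, for which property $(\star)$ was proved by Czudek \cite{Czudek}. Without it we still have Theorem \ref{t:E} and Corollary \ref{c:discrete}. However, the group need not be virtually free, and we do not know how to replace the tree used in Proposition \ref{p:finite}.

\end{document}
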